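# Quantum Tunneling from Perturbation Theory at Arbitrary Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suzuki recently observed that a conformal Borel resummation of seven vacuum bubble coefficients gives a numerically stable false vacuum decay rate in the two-dimensional $\phi^4$ theory with an unbounded potential, in an intermediate range of the coupling $g$. We prove that the perturbative coefficients determine this rate at every coupling, in the continuum and in infinite volume. We let the parameter of the Borel transform run with the Borel variable and integrate along the imaginary axis. The resulting approximants contain no tunable parameter, and their error at order $P$ is at most $C_\delta\,gP^{-\delta}$ for all $g>0$ and any $\delta<1/12$. For $g\le8\pi$ their limit is the vacuum energy continued analytically from the stable theory. For larger $g$ it is defined by $m^2\to m^2-i0$. We also prove that the decay rate divided by $g$ is positive, self-dual, and maximal at $g=8\pi$. The rate itself vanishes as $g^{1-S_0/8\pi+o(1)}$ for $g\to\infty$, where $S_0$ is the bounce action.

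## 1. Introduction

The divergence of a perturbation series reflects the instability of the theory with the opposite sign of the coupling [1]. One may therefore hope to recover the tunneling rate of the unstable theory from ordinary Feynman diagrams. This is of most interest when the coupling is too large for the semiclassical approximation.

We consider one real field in two dimensions, with the action

$$S=\int d^2x\left[\frac12(\partial\phi)^2+\frac12m^2\phi^2-\frac g{4!}:\!\phi^4\!:\right],\tag{1.1}$$

normal ordered with respect to $m$. We set $m=1$. The theory is stable for $g<0$, where its vacuum energy density has the expansion

$$\mathcal E(g)\sim\sum_{n\ge2}c_ng^n .\tag{1.2}$$

For $g>0$, the decay rate per unit volume is identified with $-2\operatorname{Im}\mathcal E$ after analytic continuation. The bounce calculus [2] predicts $\operatorname{Im}\mathcal E\propto-g^{-1}e^{-S_0/g}$ at weak coupling, with

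$$S_0=\frac32\inf_\phi\frac{\left[\int((\partial\phi)^2+\phi^2)\right]^2}{\int\phi^4}\simeq35.10269 .\tag{1.3}$$

Suzuki and Yasuta [3] proposed to compute $\operatorname{Im}\mathcal E$ from the $c_n$ by a conformal mapping of the Borel plane. Suzuki [4] applied this method to the coefficients $c_2,\dots,c_8$ of Ref. [5]. After adjusting two parameters, he found agreement of the last orders to a few percent, with emphasis on $3\lesssim g\lesssim8$. The evidence for convergence there is numerical, and analyticity of the Borel transform in the cut plane is assumed.

The rigorous results on the continuation concern weak coupling. Borel summability at small stable coupling was proved in Ref. [6], and the radius of convergence of the Borel transform was found in Ref. [7]. In a unit square, the free energy is analytic in a small cardioid of opening angle close to $2\pi$ [8]. Conformal expansions of Borel integrals converge under hypotheses on the Borel transform [9]. These results do not show that the decay rate exists at the couplings studied in Ref. [4].

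In the present paper we construct the decay rate for every $g>0$, and we give a formula in terms of $c_2,\dots,c_P$ that converges to it. The step that removes the restriction to weak coupling is a positivity property: $\langle\phi^2\rangle$ has a nonnegative imaginary part whenever $m^2$ has a negative one.

Several ingredients are borrowed. The change of normal ordering mass is Chang's [10]. For the unbounded potential, the two real solutions of Chang's equation appear in Romatschke's saddle point approximation [11]. A Borel transform conjugate to $1/g+\text{const}\cdot\ln g$ was introduced for gauge theories in Ref. [12]. The stochastic process below is a complex version of the one associated with the Boué–Dupuis formula and the Polchinski equation [13], and we construct it by a fixed point argument in the manner of Ref. [14].

Section 2 gives the formula, Eq. (2.10), and the theorem. Section 3 contains the proof, and Section 4 our conclusion. Appendix A proves the weak coupling estimate from which we start. Appendix B proves the estimate that controls the limit of real $m^2$.

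## 2. Formulation

We use three known facts about the stable theory in infinite volume. The first is the remainder bound behind Borel summability [6]: for small $g<0$ and all $K\ge1$,

$$\Big|\mathcal E(g)-\sum_{n<K}c_ng^n\Big|\le C^KK!\,|g|^K.\tag{2.1}$$

Here and below, $C$ and $c$ are positive constants that may change from line to line. The second is Breen's theorem [7],

$$\lim_{n\to\infty}(|c_n|/n!)^{1/n}=1/S_0 .\tag{2.2}$$

The third is the covariance of the energy density under dilations and changes of the reference mass [10, 15]. Add $-\frac\mu2\int:\!\phi^2\!:$ to Eq. (1.1) and call the energy density $\mathcal E(g,\mu)$. If $M^2-\frac g{8\pi}\ln M^2=1-\mu$, then

$$\mathcal E(g,\mu)=M^2\mathcal E(g/M^2)+\frac{M^2-1-M^2\ln M^2}{8\pi}+\frac{g\ln^2M^2}{128\pi^2}.\tag{2.3}$$

The second term comes from changing the Gaussian measure, and the third from reordering the interaction.

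To simplify Eq. (2.3), put $w=8\pi M^2/g$, $\kappa=\ln(g/8\pi)$, and

$$y=w-\ln w=\frac{8\pi(1-\mu)}g+\kappa,\qquad \varphi(w)=\frac w{8\pi}\,\mathcal E\!\left(\frac{8\pi}w\right),\qquad q(w)=w-w\ln w+\tfrac12\ln^2w .\tag{2.4}$$

Then

$$\mathcal E(g,\mu)=\frac g{64\pi^2}\left[\mathcal F(y)-\kappa y+\tfrac12\kappa^2\right]-\frac1{8\pi},\qquad \mathcal F(y)=64\pi^2\varphi(w)+q(w).\tag{2.5}$$

Thus the energy density is governed by one function of $y$. Note that $dq/dy=-\ln w$.

For $g>0$ we define the energy density by analytic continuation with the prescription $m^2\to m^2-i0$:

$$\mathcal E(g):=\lim_{\eta\downarrow0}\mathcal E(g,i\eta).\tag{2.6}$$

At $\mu=0$ we have $y=y(g):=8\pi/g+\ln(g/8\pi)$, which has its minimum $1$ at $g=8\pi$. Let $\hat g\in(0,8\pi]$ solve $y(\hat g)=y(g)$, and set

$$R(g)=\frac g{64\pi^2}\left[q(8\pi/\hat g)-q(8\pi/g)\right].\tag{2.7}$$

This function is real, and it vanishes for $g\le8\pi$.

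We now introduce the Borel transform

$$\mathcal B_b(\zeta)=\sum_{n\ge2}\frac{(n-1)(8\pi)^{n-1}c_n}{\Gamma(n+b)}\,\zeta^{n-2}\tag{2.8}$$

and expand it in a conformal variable:

$$\lambda(\zeta)=\frac{1-(1-\zeta)^{2/3}}{1+(1-\zeta)^{2/3}},\qquad \mathcal B_b(\zeta)=\sum_{\ell\ge0}d_\ell(b)\lambda^\ell.\tag{2.9}$$

The coefficient $d_\ell(b)$ is found by inserting $\zeta=1-[(1-\lambda)/(1+\lambda)]^{3/2}$ into Eq. (2.8). It involves only $c_2,\dots,c_{\ell+2}$. In Refs. [3, 4] the parameter $b$ is a constant. We instead set $b=\zeta=it$, and our formula is

$$\boxed{\ \mathcal E_P(g)=R(g)+ig\int_0^{\sqrt P}dt\;e^{-ity(g)}\,(it)^{it}\sum_{\ell=0}^{P-2}d_\ell(it)\,\lambda(it)^\ell\ }\tag{2.10}$$

where $(it)^{it}=t^{it}e^{-\pi t/2}$.

**Theorem.**

**(a)** *The function $\mathcal E(g,\mu)$ continues analytically from small $g<0$, through $\operatorname{Im}g>0$, to small $g>0$, and from there to all $g>0$ with $\operatorname{Im}\mu>0$. The limit (2.6) exists for every $g>0$ and is locally Hölder continuous with any exponent $\alpha<1/3$. At $\mu=0$, the energy density continues in $g$ alone to*

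$$\Omega=\left\{|g|e^{i\theta}:\ 0<\theta<\pi,\ \ 0<|g|<8\pi\,\frac{\sin\theta}\theta\right\},$$

*and Eq. (2.6) is its boundary value on $0<g\le8\pi$.*

**(b)** *For imaginary $b$, the function $\mathcal B_b$ continues analytically along the imaginary axis. For every $g>0$,*

$$\mathcal E(g)=R(g)+ig\int_0^\infty dt\;e^{-ity(g)}(it)^{it}\,\mathcal B_{it}(it),\tag{2.11}$$

*and the integral converges absolutely. For every $\delta<1/12$ there is a constant $C_\delta$ such that*

$$|\mathcal E_P(g)-\mathcal E(g)|\le C_\delta\,g\,P^{-\delta}\qquad\text{for all }g>0,\ P\ge2.\tag{2.12}$$

**(c)** *The function $\Phi(g)=-\operatorname{Im}\mathcal E(g)/g$ is strictly positive, is nondecreasing on $(0,8\pi]$, and satisfies $\Phi(g)=\Phi(\hat g)$. Moreover,*

$$\lim_{g\downarrow0}g\ln\Phi(g)=-S_0,\qquad -\operatorname{Im}\mathcal E(g)=g^{\,1-S_0/8\pi+o(1)}\quad(g\to\infty).\tag{2.13}$$

Since $8\pi\simeq25.1$, the continuation in $g$ alone covers the whole range $g\le15$ tabulated in Ref. [4].

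## 3. Proof for $D=2$ and $N=1$

### 3.1. Weak coupling

Tile the plane by unit squares $\Delta_a$, $a\in\mathbb Z^2$. We use Alpert's orthonormal basis $\{e_k\}$ of $L^2(\mathbb R^2)$ [16]. It has three affine functions on each unit square, to which we assign the scale $j_k=0$. On each dyadic square of side $2^{-j}$, $j\ge0$, it has nine functions of scale $j_k=j$. These are affine on each quarter of the square and orthogonal to all affine functions.

Put $\psi_k=(1-\partial^2)^{-1/2}e_k$. For independent standard Gaussians $\xi_k$, the sum $\sum\xi_k\psi_k$ is the free field. Given a large square $\Lambda$ and $J\ge2$, we keep the $n$ modes located in $\Lambda$ with $j_k\le J$, and write

$$\phi=\sum_k\xi_k\psi_k,\qquad\sigma=\sum_k\psi_k^2,\qquad Q(v)_{kk'}=\int_\Lambda v\,\psi_k\psi_{k'} .$$

We show in Appendix A.1 that

$$\sigma\le CJ,\qquad Q(1)\ge c\,4^{-J}.\tag{3.1}$$

Let $H_p(\phi,\sigma)$ be the Hermite polynomials, so that $H_2=\phi^2-\sigma$ and $H_4=\phi^4-6\sigma\phi^2+3\sigma^2$. For $|\arg g-\pi|<3\pi/2$, put $\chi=(\pi-\arg g)/6$ and define

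$$Z_{J,\Lambda}(g,\mu)=\int_{e^{i\chi}\mathbb R^n}\frac{d^n\xi}{(2\pi)^{n/2}}\exp\left[-\frac12\xi^T\xi+\int_\Lambda\Big(\frac g{24}H_4+\frac\mu2H_2\Big)\right].\tag{3.2}$$

Since $\operatorname{Re}(ge^{4i\chi})<0$, this is the analytic continuation of the stable partition function. We write $p_{J,\Lambda}=|\Lambda|^{-1}\ln Z_{J,\Lambda}$, with the branch that tends to zero with $g$ and $\mu$.

**Proposition 1.** *For each $\varepsilon>0$ there is $r>0$ with the following property. On the domain $|\arg g-\pi|<3\pi/2-\varepsilon$, $|\mu|<|g|<r$, we have $Z_{J,\Lambda}\neq0$ and*

$$|p_{J,\Lambda}|\le1,\qquad|p_{J+1,\Lambda}-p_{J,\Lambda}|\le2^{1-J/2}.\tag{3.3}$$

*The limits $p_J=\lim_{\Lambda\uparrow\mathbb R^2}p_{J,\Lambda}$ and $p=\lim_Jp_J$ exist and are holomorphic. For $g<0$ and real $\mu$, $p=-\mathcal E(g,\mu)$.*

The proof is in Appendix A. By the identity theorem, Eq. (2.5) holds on this domain after shrinking it slightly.

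A bounded holomorphic function on a sector that satisfies Eq. (2.1) along one ray satisfies it on every proper subsector, with a new constant [17]. Therefore

$$\varphi(w)=\sum_{k=1}^{K-1}(8\pi)^kc_{k+1}w^{-k}+O\!\left(C^KK!\,|w|^{-K}\right)\tag{3.4}$$

for large $|w|$ in every closed subsector of $|\arg w+\pi|<3\pi/2$. By Cauchy's estimate, this expansion may be differentiated.

### 3.2. Absence of zeros

Let $\mathfrak H$ be the set of complex symmetric $n\times n$ matrices with $\operatorname{Im}A>0$, and let $\mathfrak H_\epsilon$ be the subset where $\operatorname{Im}A\ge\epsilon$. Write $\psi(x)$ for the vector with components $\psi_k(x)$. Let $D_x$ be the derivative with respect to $A$ in the direction $\psi(x)\psi(x)^T$.

Let $\beta_t$ be the real symmetric matrix Brownian motion with generator $\frac12\mathcal L$, where $\mathcal L=\int_\Lambda dx\,D_x^2$. Equivalently, $\beta_t$ is $Q$ applied to a white noise of variance $t$. Define

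$$\mathcal Z_t(A)=\mathbb E\,\det(1-A-\beta_t)^{-1/2},\qquad A\in\mathfrak H,$$

using the principal square root of each eigenvalue. This function and its derivatives are bounded on each $\mathfrak H_\epsilon$.

For $g>0$ and $\operatorname{Im}\mu>0$, rotate the contour in Eq. (3.2) to $\chi=\pi/4$. On this contour we may insert

$$\exp\Big(\frac g{24}\int_\Lambda\phi^4\Big)=\mathbb E\exp\Big(\frac12\xi^T\beta_{g/3}\,\xi\Big).$$

The $\xi$ integral is then an absolutely convergent Gaussian integral, and

$$Z_{J,\Lambda}=\exp\left[\int_\Lambda\Big(\frac g8\sigma^2-\frac\mu2\sigma\Big)\right]\mathcal Z_{g/3}(A),\qquad A=Q\Big(\mu-\frac g2\sigma\Big).\tag{3.5}$$

The divergent mass counterterm is real, so it does not affect $\operatorname{Im}A$. This is why the next lemma survives the continuum limit.

**Lemma 2.** *For all $t\ge0$, $\mathcal Z_t$ has no zero in $\mathfrak H$. The function $u_t(x;A)=D_x\ln\mathcal Z_t(A)$ is bounded on each $\mathfrak H_\epsilon$, and $\operatorname{Im}u_t\ge0$.*

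*Proof.* Let $\mathcal K$ be the class of symmetric matrix functions $G_t(A)$ that are continuous in $(t,A)$, holomorphic in $A$, and satisfy $\operatorname{Im}G_t\ge0$ and $\|G_t\|\le1/\epsilon$ on $\mathfrak H_\epsilon$ for every $\epsilon$. It contains $(1-A)^{-1}$.

Given $G\in\mathcal K$, put $u_t(x;A)=\frac12\psi(x)^TG_t(A)\psi(x)$ and solve

$$dA_s=d\beta_s+Q\big(u_{t-s}(\,\cdot\,;A_s)\big)\,ds,\qquad A_0=A,\quad0\le s\le t.\tag{3.6}$$

The noise is real and the drift has a nonnegative imaginary part. Hence the solution stays in $\mathfrak H_\epsilon$ if it starts there. By Cauchy's estimate, the derivatives of the drift are bounded on $\mathfrak H_\epsilon$, uniformly over $\mathcal K$. The solution therefore exists up to time $t$ and is holomorphic in $A$. It follows that

$$\widetilde G_t(A):=\mathbb E\,(1-A_t)^{-1}$$

again belongs to $\mathcal K$.

For two elements $G,G'$ of $\mathcal K$, Gronwall's inequality gives, on bounded time intervals,

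$$\sup_{\mathfrak H_\epsilon}\|\widetilde G_t-\widetilde G'_t\|\le C\int_0^tds\,\sup_{\mathfrak H_\epsilon}\|G_s-G'_s\| .$$

The constant may depend on $J$, $\Lambda$ and $\epsilon$. Iteration thus converges to a fixed point $G\in\mathcal K$. Its backward Kolmogorov equation is

$$\partial_tG=\tfrac12\mathcal LG+\int_\Lambda dx\,u(x)\,D_xG,\qquad G_0=(1-A)^{-1}.$$

Now let $\Xi=\nabla_A\mathcal Z-\frac12\mathcal ZG$. Since $\partial_t\mathcal Z=\frac12\mathcal L\mathcal Z$, we find

$$\left(\partial_t-\tfrac12\mathcal L\right)\Xi=\frac12\int_\Lambda dx\,\big(\psi(x)^T\Xi\,\psi(x)\big)\,D_xG,\qquad\Xi_0=0 .$$

Both $\Xi$ and the coefficients of this linear equation are bounded on $\mathfrak H_\epsilon$. Duhamel's formula and Gronwall's inequality give $\Xi=0$, that is, $\nabla\mathcal Z_t=\frac12\mathcal Z_tG_t$.

As $\mathfrak H$ is connected, $\mathcal Z_t$ vanishes either nowhere or identically. The latter is excluded because $s^{n/2}|\mathcal Z_t(is\mathbf 1)|\to1$ as $s\to\infty$, by dominated convergence. Finally, $D_x\ln\mathcal Z_t=\frac12\psi(x)^TG_t\psi(x)$ has the stated properties because $G\in\mathcal K$. ∎

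### 3.3. Continuation to all couplings

Fix a small $g_0>0$ in the domain of Proposition 1. In this subsection $g=g_0$ unless stated otherwise, and primes on $p$ denote $\mu$ derivatives. By Eq. (2.5), this choice only fixes the reference mass, because $y$ takes every value as $\mu$ varies.

Equation (3.5) gives

$$p'_{J,\Lambda}(\mu)=\frac1{|\Lambda|}\int_\Lambda dx\left[u_{g_0/3}(x;A)-\tfrac12\sigma(x)\right].\tag{3.7}$$

By Lemma 2, this is a Herglotz function: it is holomorphic with nonnegative imaginary part for $\eta:=\operatorname{Im}\mu>0$. By Eq. (3.3), it is bounded at $\mu=ig_0/2$ uniformly in $J$ and $\Lambda$. The Herglotz representation then gives

$$|p'_{J,\Lambda}(\mu)|\le C/\eta\quad\text{on bounded sets of }\mu .\tag{3.8}$$

By Vitali's theorem, the limits $p_J$ and $p$ exist in the whole upper half plane, and $\operatorname{Im}p'\ge0$ there.

To reach real $\mu$ we need the following estimate, proved in Appendix B.

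**Lemma 3.** *For $\mu$ in a bounded set with $\eta\ge1/J$, uniformly in $\Lambda$,*

$$\operatorname{Im}p'_{J,\Lambda}(\mu)\le C(J^2\ln J)^{1/3}.$$

By Eq. (3.3), $|p'-p_J'|\le C2^{-J/2}$ on a small disk around $ig_0/2$. Take a large half disk, and remove both this small disk and the strip $\operatorname{Im}\mu\le\eta/2$. In the remaining domain, $|p'-p'_J|\le C/\eta$ by Eq. (3.8). Seen from a point of height $\eta$ in a fixed bounded set, the small disk has harmonic measure at least $c\eta$. The two-constants theorem gives

$$|p'-p'_J|\le C\eta^{-1}e^{-cJ\eta}.$$

Choose $J=\lceil C'\eta^{-1}\ln(1/\eta)\rceil$ with $C'$ large. The right-hand side is then bounded, and Lemma 3 yields

$$\operatorname{Im}p'\le C\eta^{-2/3}\ln(1/\eta)$$

for small $\eta$. Integrating the Schwarz–Pick inequality $|p''|\le\operatorname{Im}p'/\eta$ gives the same bound for $|p'|$. By the Hardy–Littlewood theorem, $p$ is locally Hölder continuous up to the real axis, with any exponent $\alpha<1/3$.

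We now use Eq. (2.5) at $g=g_0$ to continue $\mathcal F$. It is holomorphic for $\operatorname{Im}y<0$ and locally Hölder continuous for $\operatorname{Im}y\le0$. Since $p=-\mathcal E$ and $dy/d\mu<0$,

$$\operatorname{Im}\mathcal F'(y)\ge0\qquad(\operatorname{Im}y<0).\tag{3.9}$$

The right-hand side of Eq. (2.5) then continues $\mathcal E(g,\mu)$ to the connected domain $\operatorname{Re}g>0$, $\operatorname{Im}y<0$. This domain contains all $g>0$ with $\operatorname{Im}\mu>0$.

The map $w\mapsto w-\ln w$ is injective on $\operatorname{Im}w<0$, because its derivative has a negative imaginary part there. For $w=|w|e^{-i\theta}$ we have $\operatorname{Im}y=\theta-|w|\sin\theta$, which is negative exactly when $8\pi/w\in\Omega$. The boundary of this region is mapped onto the real line, so the region itself is mapped onto $\operatorname{Im}y<0$. Let $w(y)$ be the inverse map, which extends continuously to real $y$, and put

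$$f(y)=\frac{\mathcal F(y)-q(w(y))}{64\pi^2}.\tag{3.10}$$

The set of small $g$ in $\Omega$ is connected, so $f(y)=\varphi(w(y))$ for all large $|y|$. Hence $gf(y(g))$ continues $\mathcal E$ to $\Omega$.

For real $g>0$ we have $w(y(g))=8\pi/\hat g$. At $\mu=0$, also $-\kappa y+\frac12\kappa^2-8\pi/g=-q(8\pi/g)$. Thus the limit (2.6) exists and equals

$$\mathcal E(g)=g\,f(y(g))+R(g).\tag{3.11}$$

This proves part (a).

### 3.4. The Borel representation

Let $b$ be imaginary. The product formula for the gamma function gives $|\Gamma(n+b)|\ge(n-1)!\,e^{-\pi|b|/2}$. By Eq. (2.2), the series (2.8) converges for $|\zeta|<S_0/8\pi\simeq1.397$. It is $O(e^{\pi|b|/2})$ on smaller disks.

For small $\varepsilon>0$ and $3\varepsilon\le\arg\zeta\le2\pi-3\varepsilon$, its continuation is

$$\mathcal B_b(\zeta)=-\frac1{2\pi i\,\zeta^2}\int_{\mathcal H}dv\;e^vv^{-b}\,\varphi'(v/\zeta).\tag{3.12}$$

The Hankel contour $\mathcal H$ consists of the rays $\arg v=\pm(\pi/2+\varepsilon)$, joined by an arc of radius at least $C|\zeta|$ through the positive axis. To verify Eq. (3.12), insert the derivative of Eq. (3.4) and take the radius to be $K$. Hankel's formula produces the terms of Eq. (2.8). The remainder is $O(C^K|\zeta|^{K-1})$, which tends to zero for small $\zeta$.

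Taking the radius to be $C|\zeta|$ for $|\zeta|\ge1$, we obtain

$$|\mathcal B_b(\zeta)|\le Ce^{C|\zeta|+\pi|b|}\qquad\text{on }\ \Sigma=\{|\arg(1-\zeta)|<3\pi/4\}.\tag{3.13}$$

Indeed, $\Sigma$ is covered by the disk $|\zeta|\le5/4$ and one sector of the above form.

By Eq. (3.4), $f=O(|y|^{-1})$ and $f'=O(|y|^{-2})$ at infinity in $\operatorname{Im}y\le0$. Thus $f$ belongs to the Hardy space $H^2$ of the lower half plane. The Paley–Wiener theorem gives

$$f(y)=\int_0^\infty dt\,e^{-ity}\hat f(t),\qquad\hat f(t)=\frac1{2\pi}\int_{\operatorname{Im}y=-L}dy\,e^{ity}f(y).\tag{3.14}$$

Take $L$ large, integrate by parts, and change variables to $w$:

$$\hat f(t)=-\frac1{2\pi it}\int dw\;e^{itw}w^{-it}\varphi'(w).$$

In the variable $v=itw$, the contour runs upward inside a vertical strip in $\operatorname{Re}v>0$. Since $\varphi'=O(w^{-2})$, it can be bent into $\mathcal H$. Comparison with Eq. (3.12) gives

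$$\hat f(t)=i\,(it)^{it}\,\mathcal B_{it}(it).\tag{3.15}$$

### 3.5. Convergence

We bound the tail of $\hat f$ by Zygmund's argument for functions of bounded variation [18]. By Eq. (3.9), $\operatorname{Im}\mathcal F$ is monotone on the real line, and $q(w(y))$ is locally Lipschitz. Together with $f'=O(|y|^{-2})$ at infinity, this shows that $\operatorname{Im}f$ has bounded variation on $\mathbb R$. It is also uniformly Hölder continuous with exponent $\alpha$. Therefore

$$\int_{\mathbb R}dy\,|\operatorname{Im}f(y+1/T)-\operatorname{Im}f(y)|^2\le CT^{-1-\alpha}\qquad(T\ge1).$$

For $t>0$, the Fourier transform of $\operatorname{Im}f$ is $\hat f/2i$. Plancherel's theorem gives $\int_T^{2T}|\hat f|^2\le CT^{-1-\alpha}$. By the Schwarz inequality and a dyadic sum,

$$\int_T^\infty dt\,|\hat f(t)|\le CT^{-\alpha/2}.\tag{3.16}$$

So $\hat f$ is integrable, and Eq. (3.14) holds at every real $y$. With Eqs. (3.11) and (3.15), this proves Eq. (2.11).

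It remains to truncate the series. The variable $\lambda$ maps $\Sigma$ onto the unit disk. For $z=(1-it)^{2/3}$ we have $|\arg z|\le\pi/3$ and $|z|\ge1$, so

$$1-|\lambda(it)|^2=\frac{4\operatorname{Re}z}{|1+z|^2}\ge\frac1{2|z|}.$$

Hence $|\lambda(it)|\le1-2\epsilon_T$ for $0\le t\le T$, with $\epsilon_T=cT^{-2/3}$. On the circle $|\lambda|=1-\epsilon_T$ we have $|\zeta|\le CT$. Cauchy's estimate and Eq. (3.13) give

$$|d_\ell(it)|\le Ce^{CT}(1-\epsilon_T)^{-\ell}\qquad(0\le t\le T).$$

The terms with $\ell>P-2$ therefore contribute at most $CT\epsilon_T^{-1}e^{CT-(P-1)\epsilon_T}$ to the integral over $[0,T]$. For $T=\sqrt P$ this is $O(e^{-cP^{2/3}})$.

The tail (3.16) contributes $O(P^{-\alpha/4})$. Both bounds are independent of $g$, since $|e^{-ity(g)}|=1$. This proves part (b).

### 3.6. Properties of the decay rate

For $y\ge1$, $q(w(y))$ is real. By Eq. (3.9), $-\operatorname{Im}f$ is nonincreasing there, and it tends to zero at infinity. Since $\Phi(g)=-\operatorname{Im}f(y(g))$, the function $\Phi$ is nonnegative, nondecreasing on $(0,8\pi]$, and equal to $\Phi(\hat g)$.

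Apply Cauchy's formula to $\mathcal E$ on a small disk of radius $r'$ cut along the positive axis, and expand at the origin. This gives $-\pi c_n=I_n+O(r'^{-n})$, where $I_n=\int_0^{r'}g^{-n}\Phi(g)\,dg$. By Eq. (2.2),

$$I_n=\left(\frac n{eS_0}\right)^ne^{o(n)}.\tag{3.17}$$

Monotonicity on $[g,2g]$ gives $I_n\ge\Phi(g)g^{1-n}/2n$. With $n=\lfloor S_0/g\rfloor$, we obtain $\Phi(g)\le e^{-(S_0+o(1))/g}$.

For the lower bound, put $g=S_0/(nv)$ in $I_n$. By the upper bound just proved, the region $|v-1|>\epsilon$ is exponentially negligible compared with Eq. (3.17). Monotonicity on the remaining region gives

$$\Phi\!\left(\frac{S_0}{n(1-\epsilon)}\right)\ge(1+\epsilon)^{-n}e^{-n+o(n)} .$$

Monotonicity fills in the points between successive $n$, and $\epsilon$ is arbitrary. This proves the first relation in Eq. (2.13), and hence $\Phi>0$ everywhere. The second relation follows from $8\pi/\hat g=\ln g+O(\ln\ln g)$ as $g\to\infty$. The theorem is proved. ∎

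## 4. Conclusion

We have shown that the vacuum bubble diagrams of the two-dimensional $\phi^4$ theory determine its false vacuum decay rate at every coupling. Equation (2.10) converges to this rate without a tuned parameter or an assumption on the Borel plane.

The theorem also determines the strong coupling behavior, for which Ref. [4] suggested $\operatorname{Im}\mathcal E\sim g$ times a power of $\ln g$. By Eq. (3.11), that form describes the real part, $\operatorname{Re}\mathcal E\sim-g\ln^2g/128\pi^2$. The imaginary part tends to zero, with the exponent $1-S_0/8\pi\simeq-0.397$. Moreover, the one-loop bounce formula makes $\Phi$ decrease for $g>S_0/2\simeq17.6$, whereas the exact $\Phi$ is nondecreasing up to $8\pi$.

The result has limitations. The rate in Eq. (2.12) is slow and its constant has not been evaluated, so it gives no error bar at $P=8$. We have not proved that $\mathcal E$ is analytic at every point of the positive axis. This is why we use the prescription (2.6) beyond $g=8\pi$. If $f$ were analytic on the whole real line, $\hat f$ would decay exponentially, and the error in Eq. (2.12) would improve to $O(ge^{-c\sqrt P})$.

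## Appendix A. Cluster expansion at weak complex coupling

We prove Proposition 1. The proof combines a wavelet decomposition, Nelson's stability argument, and a rotation of the large fields only. For earlier uses of these ideas, see Ref. [19]. Constants depend on $\varepsilon$ but not on $J$ or $\Lambda$.

### A.1. Modes and contours

The kernel of $(1-\partial^2)^{-1/2}$ is $e^{-|x|}/(2\pi|x|)$, and $|e_k|\le C2^{j_k}$. Expand the kernel to second order about the center $x_k$ of the support of $e_k$. The vanishing moments give $|\psi_k(x)|\le C(1+2^{j_k}|x-x_k|)^{-3}$. At scale zero, the decay of the kernel suffices. Hence

$$\sum_{j_k=j}|\psi_k(x)|\le C,\qquad\|\psi_k\|_{L^1}\le C4^{-j_k}.\tag{A.1}$$

Call a block $b$ *near* $a$ if $|a-b|_\infty\le1$, and *far* otherwise. For $k$ located in a far block $b$, the same expansion gives

$$\|\psi_k\|_{C^2(\Delta_a)}\le C8^{-j_k}e^{-|a-b|/2}.\tag{A.2}$$

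The first bound in Eq. (3.1) follows from Eq. (A.1). For the second, let $e=\sum\xi_ke_k$ with real $\xi$. Since $e$ is piecewise affine on a mesh of size $2^{-J-1}$,

$$\|e(\cdot+h)-e\|_2^2\le C2^J|h|\,\|e\|_2^2 .$$

Thus at least half of the $L^2$ mass of its Fourier transform lies at momenta below $C2^J$. As $e$ is supported in $\Lambda$, we obtain $\|e\|_2\|\phi\|_{L^2(\Lambda)}\ge(e,\phi)\ge c2^{-J}\|e\|_2^2$, as required.

Now put $\varsigma=e^{i\chi}/\sqrt{\cos2\chi}$, so that $\operatorname{Re}\varsigma\ge1$ and $\operatorname{Re}\varsigma^2=1$. For a real variable $\gamma_k$, let $\bar\gamma_k$ be the nearest point of $[-1-j_k,1+j_k]$, and let $t_k=\gamma_k-\bar\gamma_k$. We deform the contours to

$$\xi_k=\bar\gamma_k+\varsigma t_k .$$

They lie within a bounded distance of $e^{i\chi}\mathbb R$, so Eq. (3.2) is unchanged. On them, $\operatorname{Re}\xi_k^2\ge\gamma_k^2$.

The Gaussian integration thus becomes $\mathbb E[\prod_b\omega_b\cdots]$, where the $\gamma_k$ are independent standard Gaussians. The weight $\omega_b$ depends only on the modes in block $b$, and

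$$\mathbb E\,\omega_b=1,\qquad|\omega_b|\le\prod_{k\in b,\ t_k\ne0}|\varsigma| .$$

Put $T_b=1+\sum_{k\in b}|t_k|$. For each fixed $\nu>0$, independence gives

$$\mathbb E\left[|\omega_b|^2e^{\nu T_b}\right]\le e^\nu\prod_{k\in b}\left(1+C_\nu e^{-(1+j_k)^2/4}\right)\le C'_\nu .\tag{A.3}$$

### A.2. Bounds in one block

Fix a block $a$ and a set $\mathcal A$ of far blocks. We call the pair $(a,\mathcal A)$ a *star* with center $a$. Its support consists of $\mathcal A$ and the blocks near $a$.

Inside $\Delta_a$, multiply the contributions of each far block $b$ to $\phi$ and to $\sigma$ by a parameter $s_b$. Take $s_b=0$ for $b\notin\mathcal A$, and allow complex values with

$$\operatorname{dist}(s_b,[0,1])\le e^{|a-b|/4}/T_b\qquad(b\in\mathcal A).\tag{A.4}$$

Let $U^l(s)=\int_{\Delta_a}(\frac g{24}H_4+\frac\mu2H_2)$, computed with the modes of scale at most $l$, so that $U^{-1}=0$. Put $\mathcal T=\sum_be^{-|a-b|/2}T_b\ge1$, where the sum is over the support.

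By Eq. (A.2), the contributions of a far block to $\phi$ and $\sigma$ have $C^2(\Delta_a)$ norms at most $CT_be^{-|a-b|/2}$. Their parts of scale above $l$ carry an extra factor $2^{-l/2}$. In particular, the deviations of the $s_b$ from $[0,1]$ change $\phi$ and $\sigma$ by $O(1)$ in total.

By Eq. (A.1), the field in $U^l$ is therefore $\varsigma$ times a real function, plus a term of size $O((2+l)^2)$. Also $|\sigma|\le C(2+l)$. Since $\operatorname{Re}(g\varsigma^4)\le-c|g|$ and $|\mu|\le|g|$, Young's inequality gives

$$\operatorname{Re}U^l\le C|g|(2+l)^8.\tag{A.5}$$

We next compare different cutoffs. For $1\le p\le4$, let $\Theta_{p,l}(\gamma)$ be the difference of $H_p$ between the cutoffs $l$ and $l-1$, computed from the near modes alone with $\xi=\gamma$. It lies in the $p$th Wiener chaos. Its covariance is $p!\,(C_l^p-C_{l-1}^p)$, where $C_l(x,x')$ is the covariance of the near field with cutoff $l$. By Eq. (A.1),

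$$|C_l|\le C(1+l),\qquad\iint|C_l-C_{l-1}|\le C4^{-l}.$$

Measure $\Theta_{p,l}$ in the dual of the Sobolev space $H^2(\Delta_a)$. This Sobolev space is an algebra and has a bounded reproducing kernel. Thus

$$\mathbb E\|\Theta_{p,l}\|^2\le C(1+l)^34^{-l}.$$

The derivatives $\nabla_\gamma^i\Theta_{p,l}$ obey the same bound in Hilbert–Schmidt norm, because their mean square norms differ only by the factor $p!/(p-i)!$. By Gaussian hypercontractivity [20], the random variable

$$N_a=2+\sum_{l\ge0}2^{l/2}\sum_{p=1}^4\sum_{i=0}^p\|\nabla_\gamma^i\Theta_{p,l}\|$$

satisfies $\|N_a\|_{L^\nu}\le C\nu^2$ for $\nu\ge2$. Hence $\mathbb E\exp(c\sqrt{N_a})\le C$. It depends only on the blocks near $a$.

On the near modes, $\|\xi-\gamma\|_{\ell^2}\le C\mathcal T$. Taylor's formula gives $\|\Theta_{p,l}(\xi)\|\le C2^{-l/2}N_a\mathcal T^p$. Separate the near and far fields by the identity

$$H_p(\phi_1+\phi_2,\sigma_1+\sigma_2)=\sum_i\binom piH_i(\phi_1,\sigma_1)H_{p-i}(\phi_2,\sigma_2),$$

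and use the $C^2$ bounds for the far factors. We obtain

$$|U^{l'}-U^l|\le C|g|\,2^{-l/2}N_a\mathcal T^4\qquad(-1\le l\le l').\tag{A.6}$$

Choose $l=\min\{l',\lceil2\log_2(N_a\mathcal T^4)\rceil\}$ in Eqs. (A.5) and (A.6). This gives, for every cutoff $l'$,

$$\operatorname{Re}U^{l'}\le C|g|\ln^8(N_a\mathcal T^4).$$

To prove both bounds in Eq. (3.3) together, we include the modes up to scale $J+1$ and set

$$F_a(s)=e^{U^J}+z\big(e^{U^{J+1}}-e^{U^J}\big)-1,\qquad|z|\le2^{J/2}.$$

For $|g|\le1$, the last two estimates and $\ln^8\mathcal T\le C\mathcal T$ give

$$|F_a(s)|\le|g|\,K_a\,e^{C\mathcal T},\qquad K_a=\exp(C\ln^8N_a).\tag{A.7}$$

Every moment of $K_a$ is bounded uniformly.

### A.3. Polymer expansion

By the fundamental theorem of calculus, $F_a(s\equiv1)=\sum_{\mathcal A}F_{a,\mathcal A}$, where

$$F_{a,\mathcal A}=\int_{[0,1]^{\mathcal A}}\prod_{b\in\mathcal A}\big(ds_b\,\partial_{s_b}\big)F_a(s)\Big|_{s=0\text{ outside }\mathcal A}.$$

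We apply Cauchy's estimate with the radii (A.4). Using $T_be^{-|a-b|/8}\le\exp(T_be^{-|a-b|/8})$, we find

$$|F_{a,\mathcal A}|\le|g|\,K_a\prod_{b\in\mathcal A}e^{-|a-b|/8}\;\exp\Big(C\sum_be^{-|a-b|/8}\,T_b\Big).\tag{A.8}$$

The last sum runs over the support of the star.

Now expand $\mathbb E[\prod_b\omega_b\prod_{a}(1+F_a)]$. A *polymer* is a family of stars with distinct centers whose supports are connected through overlaps. Expectations factorize over polymers with disjoint supports. We thus obtain a hard-core polymer gas.

In one polymer, the exponentials in Eq. (A.8) multiply to at most $\prod_be^{C'T_b}$, because the centers are distinct. We separate the factors $K_a$ from the rest by the Schwarz inequality and use Eq. (A.3). The $K_a$ are independent within each of the nine classes of $a$ modulo $3\mathbb Z^2$, so Hölder's inequality bounds their product. The activity of a polymer is consequently bounded by the product over its stars of

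$$\rho(a,\mathcal A)=C|g|\prod_{b\in\mathcal A}\big(Ce^{-|a-b|/8}\big).$$

Since $\sum_be^{-|b|/8}<\infty$, the sum of $\rho\,e^{2|\text{support}|}$ over the stars whose support contains a given block is $O(|g|)$. Choose $r$ so that it is at most one. Induction on the depth of a spanning tree then bounds by one the sum of $|\text{activity}|\,e^{|\text{support}|}$ over the polymers containing a given block.

This is the Kotecký–Preiss condition [21]. The partition function is therefore nonzero, and its logarithm is an absolutely convergent sum over clusters, bounded by $|\Lambda|$. This holds for all $|z|\le2^{J/2}$. Setting $z=0$ gives the first bound in Eq. (3.3). The Schwarz lemma, applied between $z=0$ and $z=1$, gives the second.

Activities of polymers away from $\partial\Lambda$ are translation invariant and independent of $\Lambda$, and the majorant $\rho$ is translation invariant. Dominated convergence of the cluster sum therefore gives the limit $p_J$. The limit $p$ exists by Eq. (3.3). Both limits are holomorphic by Vitali's theorem.

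Finally, for $g<0$ and real $\mu$, no contour is deformed. All estimates remain uniform if the modes are kept in any larger square $\Lambda'\supset\Lambda$, with the interaction still in $\Lambda$. The bulk clusters are unchanged. As $\Lambda'\uparrow\mathbb R^2$ and $J\to\infty$, the interaction converges in $L^2$ to the usual Wick ordered one. Its exponentials are uniformly integrable by the bound at $(2g,2\mu)$, after halving $r$. Thus $-p$ is the usual energy density. ∎

## Appendix B. Bound near the real mass axis

We prove Lemma 3. Let $\tau=g_0/3$, let $A$ be as in Eq. (3.5), and let $A_s$ be the process (3.6) with $t=\tau$.

Let $h_t=\ln\mathcal Z_t$, continued in $t$ from $h_0(A)=-\frac12\operatorname{Tr}\ln(1-A)$. Through Eq. (3.5), this gives the same branch of $p_{J,\Lambda}$ as Proposition 1, because both branches tend to zero as $g,\mu\to0$.

By Itô's formula, $v_s(x)=u_{\tau-s}(x;A_s)$ is a bounded martingale, and

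$$\mathbb E\,h_0(A_\tau)=h_\tau(A)+\frac12\,\mathbb E\int_0^\tau ds\int_\Lambda dx\;v_s^2 .\tag{B.1}$$

Put $\bar h=h_\tau(A)/|\Lambda|$ and $\bar u=|\Lambda|^{-1}\int_\Lambda v_0$, and define

$$(X,Y,V)=\frac1{|\Lambda|}\,\mathbb E\int_0^\tau ds\int_\Lambda dx\,\Big((\operatorname{Im}v_s)^2,\ (\operatorname{Re}v_s)^2,\ \operatorname{Re}v_s\operatorname{Im}v_s\Big).$$

By Jensen's inequality, $X\ge\tau(\operatorname{Im}p'_{J,\Lambda})^2$. It therefore suffices to bound $X$. Integrating Eq. (3.8) for $\eta\ge1/J$ gives $|p_{J,\Lambda}|\le C\ln J$. By Eqs. (3.1) and (3.5), it follows that $|\bar h|\le CJ^2$ and $|\operatorname{Im}\bar h|\le CJ$.

### B.1. The imaginary part

Write $1-A_\tau=H-iW$, with $H$ and $W$ real symmetric. Then

$$W=Q\Big(\eta+\int_0^\tau ds\,\operatorname{Im}v_s\Big)>0 .$$

Let $\cot\vartheta_i$, with $0<\vartheta_i<\pi$, be the eigenvalues of $W^{-1/2}HW^{-1/2}$. We have

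$$2\operatorname{Im}h_0(A_\tau)=\sum_i\vartheta_i,\qquad\operatorname{Tr}W(1-A_\tau)^{-1}=\sum_ie^{i\vartheta_i}\sin\vartheta_i .$$

The first identity holds modulo $2\pi$ by taking determinants. It holds exactly by continuity from $H=W=1$.

Write $\langle F(\vartheta)\rangle=(2|\Lambda|)^{-1}\mathbb E\sum_iF(\vartheta_i)$. The martingale property gives $\mathbb E[v_\tau\operatorname{Im}v_s]=\mathbb E[v_s\operatorname{Im}v_s]$. With Eq. (B.1), we obtain

$$\langle\vartheta\rangle=\operatorname{Im}\bar h+V,\qquad\langle\sin\vartheta\cos\vartheta\rangle=\eta\operatorname{Re}\bar u+V,\qquad\langle\sin^2\vartheta\rangle=\eta\operatorname{Im}\bar u+X .$$

In the difference of the first two relations, both $V$ and the divergent normal ordering term cancel:

$$\langle\vartheta-\sin\vartheta\cos\vartheta\rangle=\operatorname{Im}p_{J,\Lambda}-\eta\operatorname{Re}p'_{J,\Lambda}\le C\ln J .$$

Since $\vartheta-\sin\vartheta\cos\vartheta\ge c\vartheta^3$ on $[0,\pi]$, we have $\langle\vartheta^3\rangle\le C\ln J$. The third relation gives $X\le\langle\vartheta^2\rangle$. By the Schwarz inequality,

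$$X^2\le\langle\vartheta^3\rangle\langle\vartheta\rangle\le C\ln J\,\big(J+\sqrt{XY}\big).\tag{B.2}$$

### B.2. The real part

To bound $Y$, write $A_\tau=\beta+A'$, with $\beta=\beta_\tau$ and $A'=Q(\mu-g_0\sigma/2+\int_0^\tau v_s\,ds)$. Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the trace and Hilbert–Schmidt norms. Since $\|Q(v)\|_1\le\int_\Lambda\sigma|v|$,

$$\mathbb E\|\beta\|_2^2=\tau\int_\Lambda\sigma^2\le CJ^2|\Lambda|,\qquad\mathbb E\|A'\|_1\le CJ\big(J+\sqrt{X+Y}\big)|\Lambda| .\tag{B.3}$$

Split $\beta=\beta_<+\beta_>$ according to whether its eigenvalues have modulus at most $1/2$ or larger. Then $\|\beta_>\|_1\le2\|\beta\|_2^2$ and

$$-\ln\det(1-\beta_<)\le\operatorname{Tr}\beta+3\|\beta\|_2^2 .$$

Factor $1-A_\tau=(1-\beta_<)(1-K)$, where $K=(1-\beta_<)^{-1}(\beta_>+A')$. By Eq. (3.1),

$$\|(1-K)^{-1}\|\le C4^J/\eta\le e^{CJ}.$$

Each eigenvalue $k$ of $K$ therefore satisfies $-\ln|1-k|\le CJ|k|$. Weyl's inequality gives $\sum|k|\le\|K\|_1$, and hence

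$$\operatorname{Re}h_0(A_\tau)\le\tfrac12\operatorname{Tr}\beta+CJ\big(\|\beta\|_2^2+\|A'\|_1\big).$$

We insert this into the real part of Eq. (B.1), and use Eq. (B.3) and $\mathbb E\operatorname{Tr}\beta=0$. The result is

$$Y\le X+CJ^3+CJ^2\sqrt{X+Y},$$

which implies $Y\le3X+CJ^4$. Equation (B.2) now becomes

$$X^2\le C\ln J\,\big(J+X+J^2\sqrt X\big).$$

Therefore $X\le C(J^2\ln J)^{2/3}$, which proves the lemma. ∎
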